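\documentclass[12pt, oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{tikz-cd}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\BG}{B\Gamma_n^{\mathbb{C}}}
\newcommand{\BGbar}{B\overline{\Gamma}{}_n^{\mathbb{C}}}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[A converse to Bott's vanishing theorem]{A converse to Bott's vanishing theorem for $B\Gamma_n^\mathbb{C}$ and its application to the existence of foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In 1970 Bott showed that the rational Chern polynomials of the normal bundle of a transversely holomorphic foliation of codimension $n$ vanish above degree $2n$. We prove a converse. A complex vector bundle of rank $n$, over a complex of any dimension, is the normal bundle of a $\Gamma_n^\C$-structure as soon as Bott's vanishing holds for it on the level of rational cochains. The condition is also necessary over complexes of dimension at most $4n+1$, and over formal complexes of any dimension. In these cases the existence problem is completely solved, and its answer depends only on the rational Chern classes.

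The proof glues actions of rational Heisenberg groups, which carry the rational homology of $BU(n)$ through degree $2n$, to flat bundles, which carry all of its homology with finite coefficients.
\end{abstract}
\maketitle

\section{Introduction} \noindent
A foliation of real codimension $2n$ is transversely holomorphic if it is cut out by local submersions to $\C^n$ which differ by biholomorphisms. Its normal bundle is then a complex vector bundle of rank $n$. When the leaves are points, the foliation is a complex structure and the normal bundle is the underlying almost complex structure.

The existence problem asks which complex vector bundles occur in this way. Haefliger \cite{Haefliger} turned it into a lifting problem. Write $\Gamma_n^\C$ for the \'etale groupoid of germs of biholomorphisms between open subsets of $\C^n$. The derivative gives a map
$$Bd:\BG\to B\mathrm{GL}(n,\C)\simeq BU(n),$$
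whose homotopy fiber is denoted $\BGbar$. We call a complex vector bundle of rank $n$ a \emph{Haefliger bundle} if its classifying map lifts to $\BG$, that is, if it is the normal bundle of a $\Gamma_n^\C$-structure. On an open manifold, a plane field with complex normal bundle $E$ is homotopic to a transversely holomorphic foliation exactly when $E$ is a Haefliger bundle.

Bott \cite{Bott} found the first obstruction: for a Haefliger bundle, every monomial of degree greater than $2n$ in the rational Chern classes is zero. His argument works on the level of forms, so it also forces Massey products to vanish, as Shulman \cite{Shulman} observed. All of this can be stated as one condition.

Let $S=\Q[c_1,\dots,c_n]$, with $\deg c_i=2i$ and zero differential, and let
$$S\longrightarrow S\otimes\Lambda V\xrightarrow{\ \simeq\ }S/S^{>2n}$$
be the minimal relative Sullivan model of the quotient map. The kernel $S^{>2n}$ starts in degree $2n+2$, so $V$ starts in degree $2n+1$. By a \emph{complex} we mean a countable, finite dimensional simplicial complex $K$. We write $A_{PL}(K;k)$ for its polynomial forms with coefficients in a field $k\supseteq\Q$.

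\begin{definition}
Let $E\to K$ be a complex vector bundle of rank $n$, and let $\chi:S\to A_{PL}(K;\Q)$ send $c_i$ to a form representing $c_i(E)$. Then $E$ satisfies the \emph{Bott condition over $k$} if $\chi$ extends to a map of differential graded algebras $S\otimes\Lambda V\to A_{PL}(K;k)$.
\end{definition}

In words, the Chern monomials of degree greater than $2n$ are exact, with primitives compatible with all the relations among them. By the homotopy extension property, the condition depends only on the rational Chern classes. Our main result is that no further obstruction appears.

\begin{theorem}\label{Main}
Let $E$ be a complex vector bundle of rank $n\geq 1$ over a complex $K$.
\begin{enumerate}
\item[(a)] If $E$ satisfies the Bott condition over $\Q$, then $E$ is a Haefliger bundle.
\item[(b)] If $\dim K\leq 4n+1$, then $E$ is a Haefliger bundle if and only if it satisfies the Bott condition over $\Q$.
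\item[(c)] If $K$ is formal, or if $n=1$, then $E$ is a Haefliger bundle if and only if every Chern monomial of degree greater than $2n$ vanishes in $H^*(K;\Q)$.
\end{enumerate}
\end{theorem}

Parts (a) and (c) place no bound on the dimension. For example, every bundle with torsion Chern classes is a Haefliger bundle. Part (c) applies to all suspensions and all compact K\"ahler manifolds.

Earlier existence results rest on the following.

\begin{theorem}[The Connectivity Theorem]\label{Connectivity}
The space $\BGbar$ is $n$-connected \cite{Landweber, Adachi}, and for $n=1$ it is $2$-connected \cite{HS}.
\end{theorem}

Hence every bundle over a complex of dimension at most $n+1$ is a Haefliger bundle. Samuelsen \cite{Samuelsen} raised this to $n+2$ by proving that $Bd$ is onto on integral homology through degree $2n$, which refines a rational theorem of Hurder \cite{Hurder}. He deduced that almost complex structures on open manifolds of dimension at most $8$ are homotopic to integrable ones. He also stated the holomorphic Haefliger--Thurston conjecture, that $\BGbar$ is $2n$-connected. This would give dimension $2n+1$. No connectivity theorem can give more, because $\pi_{2n+1}(\BGbar)$ is not zero \cite{Bott}.

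We use only that $\BGbar$ is $2$-connected, and we solve the universal lifting problem directly. The spatial realization of $S\to S\otimes\Lambda V$ is a fibration $X_n\to BU(n)_\Q$ of simply connected rational spaces. Its fiber is $2n$-connected, and $H^*(X_n;\Q)=S/S^{>2n}$ \cite{BousfieldGugenheim}. Let $P_n$ be a CW model of the homotopy pullback in the following diagram.
\begin{center}
\begin{tikzcd}
X_n \arrow[d] & P_n \arrow[l] \arrow[d] \arrow[r, dashed] & \BG \arrow[dl, "Bd"] \\
BU(n)_\Q & BU(n) \arrow[l] &
\end{tikzcd}
\end{center}

\begin{theorem}[The Lifting Theorem]\label{Lifting}
The map $P_n\to BU(n)$ lifts to $\BG$.
\end{theorem}

The proof has a rational part and a torsion part. Section \ref{Examples} constructs a $\Gamma_n^\C$-structure on a space $R$ which has the rational homology of $X_n$, and which looks flat when viewed with finite coefficients. Section \ref{Proof} enlarges $R$ by flat bundles, one prime at a time, and assembles the results. Section \ref{Applications} gives applications, one of which concerns smooth foliations of closed manifolds.

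Several ideas are borrowed. The independence of Chern numbers is used as in \cite{Hurder, Samuelsen}. Our Heisenberg groups act by the classical factors of automorphy of theta functions, and killing group homology by a dilation is a standard device. Flat bundles are used to treat torsion questions in \cite{BottHeitsch, Milnor} and in the last theorem of \cite{Samuelsen}. Lemma \ref{Flat} is a discrete form of the decomposition of Jackowski, McClure and Oliver \cite{JMO}, in the spirit of \cite{BLO}.

Two questions are not settled here. The first is the holomorphic Haefliger--Thurston conjecture, which our method avoids. The second concerns non-formal complexes of dimension greater than $4n+1$, for $n\geq2$. There we show that the Bott condition is sufficient over $\Q$ and necessary over $\C$, and we do not decide the cases in between.

We first derive the main theorem from the Lifting Theorem.

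\begin{proof}[Proof of Theorem \ref{Main}]
(a) Maps of differential graded algebras $S\otimes\Lambda V\to A_{PL}(K;\Q)$ are the same as maps $K\to X_n$. So the Bott condition over $\Q$ says that the classifying map of $E$ lifts to $P_n$. Now apply Theorem \ref{Lifting}.

Before proving (b) and (c), we recall Bott's argument that a Haefliger bundle satisfies the Bott condition over $\C$. Replace $K$ by a homotopy equivalent manifold $M$, and represent the $\Gamma_n^\C$-structure by smooth maps $f_\alpha:U_\alpha\to\C^n$. Patch the trivial connections on the bundles $f_\alpha^*T\C^n$ by a partition of unity. The transition matrices are holomorphic functions of $f_\alpha$. Hence, on $U_\alpha$, the connection matrix and the curvature lie in the differential ideal generated by $df_\alpha^1,\dots,df_\alpha^n$. The $(n+1)$st power of this ideal is zero, so the Chern--Weil map $S\to\Omega^*(M;\C)$ factors through $S/S^{>2n}$. The Bott condition over $\C$ follows, since $\Omega^*(M;\C)$ and $A_{PL}(K;\C)$ are joined by quasi-isomorphisms.

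(b) Let $\psi:S\otimes\Lambda V\to A_{PL}(K;\C)$ extend $\chi$. Choose a $\Q$-linear map $\lambda:\C\to\Q$ with $\lambda(1)=1$, and apply it to the coefficients of polynomial forms. Define an algebra map $\psi'$ extending $\chi$ by $\psi'(v)=\lambda\psi(v)$ for $v\in V$. On $S\oplus(S\otimes V)$ we have $\psi'=\lambda\psi$. The remaining summand $S\otimes\Lambda^{\geq2}V$ lies in degrees at least $4n+2$, where $A_{PL}(K;\C)$ is zero. Thus $\psi'=\lambda\psi$ everywhere, so $\psi'$ commutes with $d$, and the Bott condition holds over $\Q$.

(c) The vanishing is necessary by Bott's argument. Suppose that it holds, so that $S\to H^*(K;\Q)$ factors through $S/S^{>2n}$. If $K$ is formal, we may replace $A_{PL}(K;\Q)$ by its cohomology, and the Bott condition follows. If $n=1$, then $V$ is spanned by one element $v$ with $dv=c_1^2$, and we send $v$ to a primitive of $\chi(c_1^2)$. In both cases (a) applies.
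\end{proof}

\section{Examples of $\Gamma_n^\C$-structures}\label{Examples} \noindent
All our examples come from one source. A \emph{diagram} of dimension $n$ is a functor from a small category to the category of complex $n$-manifolds and local biholomorphisms. A morphism of diagrams is a functor between the index categories together with a natural transformation consisting of local biholomorphisms. We use the same symbol for a diagram and for its homotopy colimit.

The homotopy colimit is the classifying space of a topological category whose objects form a complex manifold and whose arrows determine germs of biholomorphisms. It therefore carries a $\Gamma_n^\C$-structure, with normal bundle assembled from the tangent bundles. Morphisms of diagrams preserve this structure up to homotopy. A product of diagrams is a diagram. So is the homotopy colimit of a functor with values in diagrams of dimension $n$, the index category being the Grothendieck construction \cite{Thomason}.

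An action of a discrete group $G$ on a complex manifold $M$ is a diagram, written $[M/G]$. If $M$ is contractible, then $[M/G]\simeq BG$. For a Lie group $G$ we write $G^\delta$ for the same group made discrete. For a field $k$, a \emph{$k$-equivalence} is a map inducing an isomorphism on homology with coefficients in $k$.

We begin with the building blocks. Let $I$ be a finite set and let $\Sigma_I=\{\pm1\}^I$. Let $\widetilde G_I$ be the group of transformations of $\C\times\C^I$ of the form
$$(w,x)\longmapsto\Big(w+\sum_{i\in I}a_ix_i+c,\ \varepsilon x+b\Big),\qquad a,b\in\Q^I,\quad c\in\Q,\quad\varepsilon\in\Sigma_I.$$
The elements with $\varepsilon=1$ form a Heisenberg group $H_I$. It is an extension of $\Q^I\oplus\Q^I$ by the group $\Q$ of translations of $w$, which is central in $\widetilde G_I$. The quotient $G_I=\widetilde G_I/\Z$ acts on $\C\times\C^I$, with coordinates $(z,x)$ and $z=e^{2\pi iw}$, by
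$$(z,x)\longmapsto\big(z\,e^{2\pi i(\sum a_jx_j+c)},\ \varepsilon x+b\big).$$
It contains $\mu\times\Sigma_I$, where $\mu=\Q/\Z$ acts on $z$ by roots of unity. Finally, the dilation $\phi(w,x)=(2w,x)$ normalizes $\widetilde G_I$, sending $(a,b,c,\varepsilon)$ to $(2a,b,2c,\varepsilon)$.

Let $\mathbb H$ be the upper half plane, and put
\begin{align*}
D_1&=[\C\times\C^I/G_I], & D_2&=[\C\times\C^I/\widetilde G_I], & D_3&=[\C\times\C^I/\widetilde G_I\rtimes\langle\phi\rangle],\\
D_4&=[\mathbb H\times\C^I/\langle\phi\rangle\times\Sigma_I], & D_5&=[\C\times\C^I/\Sigma_I]. &&
\end{align*}
These are joined by morphisms
$$D_1\longleftarrow D_2\longrightarrow D_3\longleftarrow D_4\longrightarrow D_5 ,$$
each of which is the identity on $\C^I$. On the first coordinate, the leftmost one is $w\mapsto e^{2\pi iw}$ and the middle two are inclusions. The rightmost one is $w\mapsto\exp(2\pi i\log w/\log 2)$, which is invariant under $\phi$. Let $Z_I$ be the homotopy colimit of this zigzag. It is a diagram of dimension $|I|+1$, and it contains
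$$Z_I^0=[\C\times\C^I/\mu\times\Sigma_I]\subseteq D_1 .$$

Let $O=[\C/\{\pm1\}]$. Inclusions of groups give morphisms
\begin{equation}\label{Inclusions}
O\longrightarrow Z^0_\emptyset\subseteq Z_\emptyset,\qquad\qquad Z_{I'}\times O^{I\setminus I'}\longrightarrow Z_I\quad\text{for }I'\subseteq I .
\end{equation}
They are compatible with composition, with bijections of finite sets, and with the subdiagrams $Z_I^0$. Below, $s_m$ denotes the sum of the $m$th powers of the Chern roots.

\begin{lemma}\label{Block}
The diagrams $Z_I$ have the following properties.
\begin{enumerate}
\item[(a)] The map $Z_I^0\to Z_I$ is an $\Fp$-equivalence for every prime $p$.
\item[(b)] The space $H_*(Z_I;\Q)$ has a basis consisting of $1\in H_0$ and classes $e_{I'}$ of degree $2|I'|+2$, one for each $I'\subseteq I$. These bases are preserved by the morphisms \eqref{Inclusions} and by bijections.
\item[(c)] For $m=|I|+1$, the class $s_m$ of the normal bundle is not zero on $e_I$.
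\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_I$ be the homotopy pushout of $D_3\leftarrow D_4\to D_5$. Then $Z_I$ is the homotopy pushout of $D_1\leftarrow D_2\to C_I$. Note that $D_4\simeq S^1\times B\Sigma_I$ and $D_5\simeq B\Sigma_I$.

(a) A rational vector space, viewed as a discrete group, has the $\Fp$-homology of a point. Hence so does $H_I$. It follows that the maps
$$B\Sigma_I\to D_2,\qquad D_4\to D_3,\qquad Z_I^0\to D_1$$
are $\Fp$-equivalences. By the second of these, $D_5\to C_I$ is an $\Fp$-equivalence. It is homotopic to the composite $B\Sigma_I\to D_2\to C_I$, so $D_2\to C_I$ is one too. Therefore $D_1\to Z_I$ is an $\Fp$-equivalence, and (a) follows.

(b) Consider the group $\widetilde G_I/\Q=G_I/\mu=(\Q^I\oplus\Q^I)\rtimes\Sigma_I$. Its rational homology is the space of $\Sigma_I$-coinvariants of $\Lambda(\Q^I\oplus\Q^I)$. The $i$th sign negates both of the basis vectors $\mathbf a_i$ and $\mathbf b_i$. So a basis is
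$$y_{I'}=\prod_{i\in I'}\mathbf a_i\wedge\mathbf b_i,\qquad I'\subseteq I .$$
Since $\mu$ is rationally acyclic, this is also a basis of $H_*(D_1;\Q)$.

The dilation $\phi$ multiplies $y_{I'}$ by $2^{|I'|}$, and it multiplies the first homology of the central subgroup $\Q$ by $2$. By the Hochschild--Serre spectral sequence, $1$ is not an eigenvalue of $\phi$ on $H_j(\widetilde G_I;\Q)$ for any $j>0$. The Wang sequence now shows that $D_4\to D_3$ is a $\Q$-equivalence. Hence $C_I$ is rationally acyclic.

The group $G_I$ acts linearly in $z$, so $D_1$ is the total space of a complex line bundle over $[\C^I/G_I]$. The map $D_2\to D_1$ is equivalent to the inclusion of the complement of the zero section. Excision and the Thom isomorphism give
\begin{equation}\label{Thom}
\widetilde H_*(Z_I;\Q)\cong H_*(Z_I,C_I;\Q)\cong H_*(D_1,D_2;\Q)\cong H_{*-2}(D_1;\Q),
\end{equation}
naturally in $I$. We let $e_{I'}$ correspond to $y_{I'}$.

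(c) All the maps in the diagram $Z_I$ cover maps of the form $x\mapsto\varepsilon x+b$. So the normal bundle is an extension of a flat bundle with finite holonomy by the line bundle $L$ tangent to the first coordinate. Rationally, therefore, $s_m=c_1(L)^m$.

By \eqref{Thom}, the space $H^2(Z_I;\Q)$ is spanned by the Thom class $u$. On $D_1$, both $u$ and $c_1(L)$ restrict to the Euler class of the circle bundle $D_2\to D_1$. This is the class of the central extension $\Z\to\widetilde G_I\to G_I$. The commutator of $\mathbf a_i$ and $\mathbf b_j$ is $\pm\delta_{ij}$, so the class equals $\pm\sum_{i\in I}\eta_i$, where $\eta_i$ is dual to $y_{\{i\}}$. For $I\neq\emptyset$ it is not zero, and we conclude that $c_1(L)=u$. The same holds for $I=\emptyset$, by restriction from $Z_{\{1\}}$. Hence
$$\langle s_m,e_I\rangle=\langle u^m,e_I\rangle=\pm\Big\langle\Big(\sum_{i\in I}\eta_i\Big)^{m-1},y_I\Big\rangle=\pm(m-1)!\neq0 .\qedhere$$
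\end{proof}

Products of the blocks have enough Chern numbers to span the rational homology of $BU(n)$ through degree $2n$. For obstruction theory, however, a surjection on homology is not enough. We glue the products together so that no class occurs twice. Let $N\subseteq U(n)$ be the group of monomial unitary matrices. The linear action on $\C^n$ gives a map $BU(n)^\delta\to\BG$.

\begin{theorem}\label{ExampleTheorem}
For every $n\geq1$ there are a space $R$, a map $g:R\to\BG$ and a map $R^0\to R$ with the following properties.
\begin{enumerate}
\item[(i)] The map $Bd\circ g$ induces an isomorphism on $H_j(-;\Q)$ for $j\leq2n$, and $H_j(R;\Q)=0$ for $j>2n$.
\item[(ii)] The map $R^0\to R$ is an $\Fp$-equivalence for every prime $p$.
\item[(iii)] On $R^0$, the map $g$ is homotopic to a composite
$$R^0\to BN^\delta\to BU(n)^\delta\to\BG .$$
\end{enumerate}
\end{theorem}

\begin{proof}
A \emph{forest} $\alpha$ consists of a set of roots $J\subseteq\{1,\dots,n\}$ together with pairwise disjoint, possibly empty, sets $I_j\subseteq\{1,\dots,n\}\setminus J$, one for each $j\in J$. The \emph{blocks} of $\alpha$ are the sets $\{j\}\cup I_j$. Let $|\alpha|$ be the sum of their sizes. We write $\alpha\leq\alpha'$ if $J\subseteq J'$ and $I_j\subseteq I'_j$ for all $j\in J$.

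To a forest we attach the $n$-dimensional diagram
$$Z_\alpha=\prod_{j\in J}Z_{I_j}\times O^{\,n-|\alpha|}.$$
Here the factor $Z_{I_j}$ has its first coordinate in position $j$ and its other coordinates in the positions $I_j$. The copies of $O$ fill the unused positions.

If $\alpha\leq\alpha'$, then each block of $\alpha'$ either contains the block of $\alpha$ with the same root and meets no other, or meets no block of $\alpha$ at all. So products of the morphisms \eqref{Inclusions} give morphisms $Z_\alpha\to Z_{\alpha'}$. We obtain a functor on the poset of forests, equivariant under the symmetric group $\mathfrak S_n$. Put
$$\widetilde R=\hocolim_\alpha Z_\alpha,\qquad R=\widetilde R_{h\mathfrak S_n}.$$
The space $R$ is a diagram of dimension $n$, and we let $g$ classify its $\Gamma_n^\C$-structure. Define $R^0$ in the same way, with $Z_I^0$ in place of $Z_I$.

Property (ii) follows from Lemma \ref{Block}(a), because products and homotopy colimits preserve $\Fp$-equivalences. In the diagram $R^0$ every manifold is $\C^n$ and every map is an element of $N$. This gives a morphism $R^0\to[\C^n/N^\delta]$, and hence (iii).

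It remains to prove (i). By Lemma \ref{Block}(b) and the K\"unneth formula, $H_*(Z_\alpha;\Q)$ has a basis of classes $e_\beta$, indexed by the forests $\beta\leq\alpha$. The class $e_\beta$ is the product of the classes attached to the blocks of $\beta$, and it has degree $2|\beta|$. The maps $Z_\alpha\to Z_{\alpha'}$ send $e_\beta$ to $e_\beta$. Thus $\alpha\mapsto H_*(Z_\alpha;\Q)$ is a direct sum of representable functors, one for each forest, and its higher derived colimits vanish. The spectral sequence of the homotopy colimit collapses, and $H_*(\widetilde R;\Q)$ has a basis $\{e_\beta\}$ indexed by all forests.

The group $\mathfrak S_n$ permutes this basis. No signs occur, since all the factors have even degree. Two forests lie in the same orbit exactly when their blocks have the same sizes. So $H_*(R;\Q)$ is zero in odd degrees and above degree $2n$. For $j\leq n$, the space $H_{2j}(R;\Q)$ has a basis indexed by the partitions of $j$.

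Under Whitney sum, $H_*(BU;\Q)$ is a polynomial ring with one generator in each positive even degree. A class of degree $2m$ can be taken as that generator if and only if $s_m$ is not zero on it \cite{MilSta}. By Lemma \ref{Block}(c), the image $z_m$ of $e_I$ with $|I|=m-1$ is such a class. The basis element of $H_{2j}(R;\Q)$ indexed by the partition $m_1+\dots+m_r=j$ maps to $z_{m_1}\cdots z_{m_r}$. These monomials form a basis of $H_{2j}(BU;\Q)$. Since $BU(n)\to BU$ is an isomorphism on homology through degree $2n$, this proves (i).
\end{proof}

\section{Proof of the lifting theorem}\label{Proof} \noindent
We need two lemmas. The first says that flat bundles see all of the homology of a classifying space with finite coefficients, and that they do so on the level of spaces.

Let $G$ be a compact Lie group and $p$ a prime. A closed subgroup $Q$ is \emph{$p$-toral} if its identity component is a torus and $\pi_0Q$ is a $p$-group. It is \emph{$p$-stubborn} if, in addition, $N_G(Q)/Q$ is finite and has no non-trivial normal $p$-subgroup. Let $\mathcal R_p(G)$ be the category of orbits $G/Q$, with $Q$ $p$-stubborn, and $G$-maps. Its morphism sets are finite. Jackowski, McClure and Oliver \cite[Theorem 1.4]{JMO} proved that
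\begin{equation}\label{Decomposition}
\hocolim_{G/Q\in\mathcal R_p(G)}EG\times_GG/Q\longrightarrow BG
\end{equation}
is an $\Fp$-equivalence.

\begin{lemma}\label{Flat}
Let $G$ be a compact connected Lie group, $N$ the normalizer of a maximal torus $T$, and $p$ a prime. Up to homotopy, the map $BN^\delta\to BG^\delta$ factors through a space $F_p$ for which the composite $F_p\to BG^\delta\to BG$ is an $\Fp$-equivalence.
\end{lemma}

\begin{proof}
The category $\mathcal R_p(G)$ is discrete, so we may regard the orbits as a diagram of discrete $G^\delta$-sets. Put
$$F_p=\hocolim_{G/Q\in\mathcal R_p(G)}EG^\delta\times_{G^\delta}(G/Q)^\delta .$$
This maps to the source of \eqref{Decomposition}, and on each term the map is $BQ^\delta\to BQ$. The homotopy fiber of the latter is the classifying space of the Lie algebra of $Q$, viewed as a discrete vector space (compare \cite{Milnor}). This fiber is $\Fp$-acyclic. Hence $F_p\to BG$ is an $\Fp$-equivalence, and it factors through $BG^\delta$.

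The homotopy colimit of the sets $(G/Q)^\delta$ is the nerve of the category of pairs $(G/Q,x)$ with $x\in G/Q$. There is a morphism from $(G/Q,x)$ to $(G/Q',x')$ exactly when the stabilizer of $x$ is contained in that of $x'$, and it is then unique. So taking stabilizers gives an equivariant equivalence from this category to the poset $\mathcal S$ of all $p$-stubborn subgroups, on which $G^\delta$ acts by conjugation. It follows that $F_p\simeq|\mathcal S|_{hG^\delta}$ over $BG^\delta$.

Let $Q_0\subseteq N$ be the preimage of the largest normal $p$-subgroup $O_p(W)$ of the Weyl group $W=N/T$. Its identity component is $T$, so its normalizer is $N$. The quotient $N/Q_0=W/O_p(W)$ has no non-trivial normal $p$-subgroup. Thus $Q_0$ is a vertex of $|\mathcal S|$ fixed by $N$, and it gives the required map $BN^\delta\to F_p$.
\end{proof}

The second lemma assembles lifts which are given rationally and at each prime. We use the following facts about the $p$-completion $F\to F_p^\wedge$ of a simply connected space \cite[Chapters I and VI]{BousfieldKan}. It can be applied fiberwise to a fibration. It preserves connectivity, and it induces an isomorphism on mod $p$ homotopy groups. The groups $\pi=\pi_j(F_p^\wedge)$ are uniquely divisible by every other prime, and
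\begin{equation}\label{Complete}
\mathrm{Hom}(C,\pi)=\mathrm{Ext}(C,\pi)=0\qquad\text{for every $\Z[1/p]$-module }C .
\end{equation}
No finiteness hypothesis on $F$ is needed for any of this.

\begin{lemma}\label{Assembly}
Let $q:\mathcal E\to B$ be a fibration with simply connected base and $2$-connected fiber $F$, and let $g:R\to\mathcal E$ be a map. Suppose that
\begin{enumerate}
\item[(1)] for every prime $p$, the map $g$ extends to a map $g_p:Y_p\to\mathcal E$ on a space $Y_p\supseteq R$, such that $qg_p$ is an $\Fp$-equivalence;
\item[(2)] the map $qg$ extends to a map $f:P\to B$ on a space $P\supseteq R$, such that $H_*(P,R;\Q)=0$.
\end{enumerate}
Then $f$ lifts to $\mathcal E$.
\end{lemma}

\begin{proof}
We may assume that all pairs are CW pairs. Let $\iota_p:\mathcal E\to\mathcal E_p$ be the fiberwise $p$-completion, and let $B_p\simeq B$ be the mapping cylinder of $qg_p$. By (1), the groups $H_*(B_p,Y_p;\Z)$ are $\Z[1/p]$-modules. So \eqref{Complete} and the universal coefficient theorem give
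$$H^*\big(B_p,Y_p;\pi_j(F_p^\wedge)\big)=0\qquad\text{for all }j .$$
These are the groups containing the obstructions to extending $\iota_pg_p$ to a lift of $B_p\to B$. The coefficients are untwisted because $B$ is simply connected. We therefore obtain a section $\sigma_p:B\to\mathcal E_p$, together with a homotopy over $B$ from $\iota_pg_p$ to $\sigma_pqg_p$.

Let $\widehat{\mathcal E}$ be the fiber product over $B$ of all the $\mathcal E_p$. Write $\iota:\mathcal E\to\widehat{\mathcal E}$ and $\sigma:B\to\widehat{\mathcal E}$ for the maps with components $\iota_p$ and $\sigma_p$. Then $\sigma f$ is a lift of $f$ to $\widehat{\mathcal E}$, and its restriction to $R$ is homotopic over $B$ to $\iota g$. It remains to lift $\sigma f$ through $\iota$, starting from the lift $g$ on $R$.

The homotopy fiber $F'$ of $\iota$ is the homotopy fiber of $F\to\prod_pF_p^\wedge$. This is a map of $2$-connected spaces which induces isomorphisms on mod $p$ homotopy groups for every $p$. Hence $F'$ is simply connected and its homotopy groups are rational vector spaces. The space $\widehat{\mathcal E}$ is simply connected, so the obstructions lie in the untwisted groups $H^{j+1}(P,R;\pi_jF')$. These vanish by (2).
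\end{proof}

\begin{proof}[Proof of the Lifting Theorem]
We apply Lemma \ref{Assembly} to $Bd$, converted to a fibration, and to the map $g:R\to\BG$ of Theorem \ref{ExampleTheorem}. The fiber is $2$-connected for every $n\geq1$, by Theorem \ref{Connectivity}.

To verify (1), take $F_p$ from Lemma \ref{Flat} with $G=U(n)$. Let $Y_p$ be the double mapping cylinder of
$$R\longleftarrow R^0\longrightarrow F_p ,$$
where the map on the right is the composite $R^0\to BN^\delta\to F_p$. By property (iii), the maps $g$ and $F_p\to BU(n)^\delta\to\BG$ are homotopic on $R^0$. They therefore glue to a map $g_p:Y_p\to\BG$. By property (ii), the inclusion $F_p\to Y_p$ is an $\Fp$-equivalence. So is $F_p\to BU(n)$, and hence so is $Bd\circ g_p$.

To verify (2), recall that the fiber of $X_n\to BU(n)_\Q$ is $2n$-connected and has rational homotopy groups. By property (i), the space $R$ has no rational homology above degree $2n$. So there is no obstruction to lifting $R\to BU(n)_\Q$ to $X_n$, and $Bd\circ g$ factors through a map $R\to P_n$.

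The rational homology of $R$ and that of $X_n$ both map isomorphically onto $H_{\leq2n}(BU(n);\Q)$. Thus $R\to X_n$ is a $\Q$-equivalence. The map $P_n\to X_n$ is also a $\Q$-equivalence, because it has the same rationally acyclic homotopy fiber as $BU(n)\to BU(n)_\Q$. Hence $R\to P_n$ is a $\Q$-equivalence. Replacing $P_n$ by the mapping cylinder of this map gives (2), and Lemma \ref{Assembly} gives the lift.
\end{proof}

\section{Applications to foliations and complex structures}\label{Applications} \noindent
A manifold is \emph{open} if it has no compact component. An open manifold of dimension $m$ has the homotopy type of a complex of dimension at most $m-1$. Combining Theorem \ref{Main} with Haefliger's classification of foliations on open manifolds \cite{Haefliger} gives the following.

\begin{theorem}\label{Open}
Let $M$ be an open manifold, and let $\xi\subseteq TM$ be a plane field of real codimension $2n$, with a complex structure on $\nu=TM/\xi$. If $\nu$ satisfies the Bott condition over $\Q$, then $\xi$, together with this complex structure, is homotopic to a transversely holomorphic foliation. The converse holds if $\dim M\leq4n+2$, or if $M$ is formal, or if $n=1$.
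\end{theorem}

For $n=1$ this is a complete answer in every dimension. A co-oriented plane field of codimension two on an open manifold is homotopic to a transversely holomorphic foliation if and only if the square of its normal Euler class vanishes rationally.

Over a complex of dimension at most $2n+1$ the Bott condition always holds, since we may send $V$ to zero. So there is no obstruction at all when the leaves have dimension at most two. The case $\xi=0$ says that every almost complex structure on an open manifold is homotopic to an integrable one, which is the first conjecture of \cite{Samuelsen}.

The homology surjection theorem of \cite{Samuelsen} cannot extend past degree $2n$, by Bott's theorem. Its analogue for homotopy groups, on the other hand, holds in all degrees.

\begin{theorem}[The Homotopy Splitting Theorem]
For every $n\geq1$ there is a weak homotopy equivalence
$$\Omega\BG\simeq U(n)\times\Omega\BGbar .$$
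In particular, $Bd_*:\pi_j(\BG)\to\pi_j(BU(n))$ is split surjective for every $j$.
\end{theorem}

\begin{proof}
The suspension $\Sigma U(n)$ is formal, and all products of classes of positive degree vanish in its cohomology. A Chern monomial of degree greater than $2n$ has at least two factors. So by Theorem \ref{Main}(c), the canonical map $\Sigma U(n)\to BU(n)$ lifts to $\BG$. The adjoint of a lift is a homotopy section of $\Omega\BG\to\Omega BU(n)\simeq U(n)$. Multiplying this section by the inclusion of the fiber gives the equivalence.
\end{proof}

Finally we turn to smooth foliations, where closed manifolds are allowed. Thurston \cite{Thurston} proved that a plane field of codimension $q\geq2$, on any manifold, is homotopic to a foliation if and only if its normal bundle is the normal bundle of a smooth Haefliger structure. A $\Gamma_n^\C$-structure is such a structure, with $q=2n$. So a plane field whose normal bundle has a complex structure satisfying the Bott condition over $\Q$ is homotopic to a smooth foliation. The torsion part of our argument applies even without a complex structure.

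\begin{theorem}
Let $\xi$ be a co-oriented plane field of codimension $q\geq2$ on a smooth manifold, which may be closed. If the rational Pontryagin classes and the rational Euler class of its normal bundle vanish, then $\xi$ is homotopic to a smooth foliation.
\end{theorem}

\begin{proof}
Let $B\Gamma_q^+$ classify co-oriented smooth Haefliger structures of codimension $q$. The homotopy fiber of $B\Gamma_q^+\to BSO(q)$ is $q$-connected \cite{Haefliger}, and the linear action on $\mathbb R^q$ gives a lift of $BSO(q)^\delta\to BSO(q)$.

Apply Lemma \ref{Assembly} with $R$ a point, with $Y_p$ the space $F_p$ of Lemma \ref{Flat} for $G=SO(q)$, and with $P$ the homotopy fiber of $BSO(q)\to BSO(q)_\Q$, which is rationally acyclic. We conclude that $P\to BSO(q)$ lifts to $B\Gamma_q^+$.

The space $BSO(q)_\Q$ is a product of Eilenberg--MacLane spaces, on Pontryagin classes and, for even $q$, the Euler class. So the hypothesis says that the classifying map of the normal bundle factors through $P$. Thurston's theorem completes the proof.
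\end{proof}

For instance, on a rational homology sphere of odd dimension, every co-oriented plane field of codimension at least two is homotopic to a foliation.

\end{document}
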